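\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Rat}{\mathrm{Rat}}

\begin{document}
\title{2-Cycles on rationally simply connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety which is rationally simply connected in the sense of de Jong, He and Starr. We prove that the group of $2$-cycles on $X$ modulo algebraic equivalence is isomorphic to $H_4(X,\ZZ)$. Thus the second Griffiths group of $X$ vanishes, and the integral Hodge conjecture holds for $2$-cycles. We then apply this to $2$-Fano weighted complete intersections and to $2$-Fano varieties of high index.
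\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{Second Griffiths group.}
For a smooth complex projective variety $X$, let $A_k(X)$ be the group of $k$-cycles modulo algebraic equivalence. The kernel of $A_k(X)\to H_{2k}(X,\ZZ)$ is the Griffiths group $\Griff_k(X)$. Voisin asked whether $\Griff_1$ vanishes for Fano varieties. Tian and Zong proved this for complete intersections (\cite{TZ}), and Minoccheri and Pan for weighted complete intersections of large index (\cite{MP}). The question is now settled: by Hu and Wu (\cite{HW}) and by Tian and Xu (\cite{TX}), $A_1(X)\simeq H_2(X,\ZZ)$ for every rationally connected $X$.

For $2$-cycles, both injectivity and surjectivity fail on rationally connected varieties. To see this, blow up a projective space along a threefold on which they fail for $1$-cycles. Lange has also found a rationally connected fivefold with $\Griff_2\neq0$ (\cite{La}). On the other hand, rational simple connectedness should do for $(k+1)$-cycles what rational connectedness does for $k$-cycles. This suggests:

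\begin{qst}
If $X$ is rationally simply connected, is $A_2(X)\simeq H_4(X,\ZZ)$?
\end{qst}

We show that the answer is yes, for the definition of de Jong, He and Starr (\cite{dJHS}) recalled in Hypothesis \ref{hyp}.

\begin{thm}\label{main}
Let $X$ be a smooth, projective, rationally simply connected complex variety. Then the cycle class map
$$A_2(X)\longrightarrow H_4(X,\ZZ)$$
is an isomorphism, and both groups are generated by ruled surfaces. In particular $\Griff_2(X)=0$, and every integral homology class of degree $4$ is algebraic.
\end{thm}

The idea is as follows. The main spaces of rational curves on $X$ are rationally connected, so the theorem on $1$-cycles applies to them. Hence a merely \emph{continuous} family of rational curves over a real surface defines an element of $A_2(X)$. We show that every element arises in this way. We then show that the element depends only on a class in $\pi_4(X,\ell)$, where $\ell$ is a line. This group is $H_4(X,\ZZ)$ by the Hurewicz theorem.

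\

\textbf{$2$-Fano varieties.}
Minoccheri and Pan propose that Chow groups become simpler as the tangent bundle becomes more positive. They prove that lines generate $\CH_1$ for several classes of $2$-Fano varieties (Fano varieties with $\mathrm{ch}_2(T_X)$ positive). In section $6$ we go one dimension higher for the same classes.

\begin{thm}\label{fano}
Let $X$ be a smooth $2$-Fano variety with an ample line bundle $\OO_X(1)$. Assume that the space of lines through a general point and the space of broken conics through two general points are both non-empty and connected. Then $A_2(X)\simeq H_4(X,\ZZ)$.
\end{thm}

We do not know how to remove the assumptions on lines and conics.

With rational coefficients, these results follow from the triviality of $\CH_0$ and $\CH_1$ by decomposing the diagonal. Their content is therefore integral. The closest earlier work on integral $2$-cycles concerns hypersurfaces: those in the $3$-Fano range (\cite{Pan}) and cubics (\cite{Mb}).

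Section $4$ adapts the disc replacement of Du, Guo and Xie (\cite{DGX}) and its version with parameters in \cite{HW}. What we add there is that the resulting family consists of stable maps, rather than signed cycles. A related stability theorem for holomorphic spheres appears in \cite{St}.

\section{Spaces of rational curves}

Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $\OO_X(1)$. Both theorems are trivial for $n\le2$, so let $n\geq3$. A \emph{line} is a rational curve of degree $1$. Let $U$ be the space of pointed free lines and $ev:U\to X$ the evaluation map. Let $T_{ev}$ be its relative tangent bundle, and $\psi$ the cotangent line at the marked point.

We call a non-proper variety or stack rationally connected if a smooth projective model is. Homology has integer coefficients.

\begin{hyp}[Rational simple connectedness]\label{hyp}
In sections $2$ to $5$ we assume:

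(1) the general fiber of $ev$ is non-empty, irreducible and rationally connected;

(2) for some $r$, the chains of $r$ free lines joining two general points form a non-empty, irreducible, rationally connected variety;

(3) $X$ has a very twisting scroll: a map $\zeta:\PP^1\to U$ such that $\zeta^*T_{ev}$ is ample, $\zeta^*ev^*T_X$ is nef, and $\deg\zeta^*\psi\le0$.
\end{hyp}

Note that $X$ is rationally connected, and that free lines have anticanonical degree at least $3$. Let $X^0\subset X$ be a dense open set over which $ev$ is proper with rationally connected fibers. We will use two theorems from the literature.

\begin{thm}\label{one}
(1) {\upshape(\cite[Theorems 1.1 and 3.2]{HW}, \cite[Corollary 1.8]{TX})} If $Y$ is a smooth, projective, rationally connected complex variety, then $A_1(Y)\simeq H_2(Y)$, and this group is generated by rational curves.

(2) {\upshape(\cite{Ti})} If $Y$ is smooth, projective and geometrically rationally connected over $\CC((t))$, then $\deg:\CH_0(Y)\to\ZZ$ is an isomorphism.
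\end{thm}

In \cite{Ti}, part (2) is deduced from the integral Hodge/Tate conjecture for $1$-cycles on rationally connected varieties, which is now \cite[Theorem 1.6]{TX}.

Let $C$ be a smooth projective curve of genus $g$. A \emph{stable section} is a map $f:C\to X$ together with trees of rational curves, called tails, attached at points $p_i\in C$. Its \emph{Abel image} is $f^*\OO_X(1)(\sum e_ip_i)\in\Pic(C)$, where the $e_i$ are the degrees of the tails. We call $f$ \emph{free} if $H^1(C,f^*T_X(-D))=0$ for all effective $D$ of degree at most $\max(2g,1)$.

\begin{thm}[\cite{dJHS}; see also {\cite[\S2]{SX}}]\label{abel}
Let $C$ be defined over an algebraically closed extension of $\CC$. For $e\gg0$ there is a component $Z_e$ of the space of stable sections of degree $e$ such that:

(1) the Abel map $Z_e\to\Pic^e(C)$ is dominant, with irreducible, rationally connected general fiber;

(2) any free map, with sufficiently many general free lines attached, lies in $Z_e$.
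\end{thm}

A \emph{star} is a contracted $\PP^1$ over a point of $X^0$, with $e$ lines attached. Stars form an irreducible family of smooth points of $\MM_{0,m}(X,e)$. They therefore lie in a single component, whose members we call \emph{main}. Let $\G_{e,m}$ be the open substack of this component where every irreducible component of the curve is free or contracted. Put $\G_e=\G_{e,0}$.

The stack $\G_{e,m}$ is smooth, its boundary has normal crossings, and each evaluation map to $X$ is smooth. For $e\ge3$, counting dimensions of multiple covers shows that automorphisms occur only in codimension at least $2$.

The general fiber of $\G_{e,1}\to X$ is irreducible. Indeed, monodromy permutes its components transitively and fixes the one containing the stars. Hence
$$Y_m:=\G_{e,m}\times_{X^m}(\G_{k,1})^m$$
is smooth and irreducible, and curves glued from members of the stacks $\G_e$ are main. Theorem \ref{abel}(2) for $C=\PP^1$, applied to a constant map and to a given free map, shows:
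\begin{itemize}
\item[$(*)$] any tree of free curves becomes main after attaching a member of $\G_k$ with $k\gg0$.
\end{itemize}

\begin{lem}\label{rc}
For $e,k\geq3$ and $m\ge0$, the stack $Y_m$ is rationally connected. In particular so is $\G_e$.
\end{lem}
\begin{proof}
We first improve $\zeta$. Moving the marked point along a fixed line gives a free curve in $U$, which we call \emph{tautological}. On it, $T_{ev}$ is a sum of copies of $\OO(-1)$ and $\psi$ has degree $-2$.

By Hypothesis \ref{hyp}(1) and (2), a suitable chain of tautological curves and very free curves in fibers of $ev$ smooths to a free curve $\eta$ on which $T_X$ is ample. Take a cover of very high degree of a general deformation of $\zeta$. Join $\eta$ to it inside a fiber of $ev$, attach a fixed large number of tautological curves, and smooth. This gives a new $\zeta$ on which $T_{ev}$, $T_X$ and $\psi^{-1}$ are all ample.

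Now define $\PP^1\to Y_m$ as follows. At $t$, each of the $m+1$ curves is a star, all of whose lines equal $\zeta(t)$. The moduli of the contracted components move along fixed very free curves in the spaces $\overline M_{0,j}$. The pullback of $T_{Y_m}$ has a filtration whose quotients are $T_X$, copies of $T_{ev}$, the bundles $T_{\overline M_{0,j}}$, and one line bundle for each node carrying a line. Each of these line bundles is $\psi^{-1}$ twisted by a bundle independent of $\zeta$. After replacing $\zeta$ by a cover, all the quotients are ample.
\end{proof}

\textbf{The map $\Psi$.}
Let $Y$ be a smooth rationally connected variety with a family of $1$-cycles on $X$. Choose a smooth projective compactification $\overline Y$ over which the family extends. By Theorem \ref{one}(1) we can define
$$\Psi:H_2(Y)\to H_2(\overline Y)\simeq A_1(\overline Y)\to A_2(X),$$
where the last map sends a curve to the surface it sweeps out. The homology class of $\Psi(z)$ is the class swept out by $z$ topologically.

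Correspondences act compatibly on $A_1$ and $H_2$. So $\Psi$ is independent of $\overline Y$, is compatible with morphisms between such varieties $Y$, is additive in the family, and vanishes for a constant family. Removing a subset of codimension $2$ does not change $H_2$. Hence $\Psi$ is also defined for smooth stacks with no automorphisms in codimension $1$, such as $Y_m$.

Fix a very general point $x\in X$ and a line $\ell$ through $x$. We identify $\ell$ with its normalization $\PP^1\to X$. Let $\N_e$ be the fiber of $\G_{e,1}$ over $x$, and let $\R_e\subset\N_e$ consist of the stable maps to $\ell$. We define $\Psi$ on $H_2(\N_e)$ through $\G_e$. For $e\geq3$ it vanishes on $H_2(\R_e)$, because $\R_e$ is unirational and its family of cycles is constant.

Attaching a fixed member of $\R_N$, $N\ge3$, at the marked point gives the \emph{stabilization} map $\N_e\to\N_{e+N}$. By additivity on $Y_1$, stabilization does not change $\Psi$.

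\section{Reduction to ruled surfaces}

If $K=\CC(B)$ is the function field of a curve, a $1$-cycle on $X_K$ sweeps out an element of $A_2(X)$. Let $P\subset A_2(X)$ be generated by the images of surfaces birational to a product of two curves. Ruled surfaces lie in $P$.

\begin{lem}\label{vertical}
Let $\mathcal Y\to\PP^1$ be a morphism from a smooth projective variety, with rationally connected general fiber. Then the difference of two sections is algebraically equivalent to a cycle supported in fibers.
\end{lem}
\begin{proof}
Let $\mathcal Y^0$ be the complement of a non-empty finite set of fibers, including all the singular ones. Apply Theorem \ref{one}(2) at each of these fibers. It allows us to change the difference by a vertical cycle, so that it has degree $0$ on all their components. Its homology class then comes from $H_2(\mathcal Y^0)$.

The smooth fibers are simply connected and the base of $\mathcal Y^0$ is affine. So $H_2(\mathcal Y^0)$ is a quotient of $H_2$ of a smooth fiber. Now apply Theorem \ref{one}(1) to that fiber and to $\mathcal Y$, which is rationally connected by \cite{GHS}.
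\end{proof}

\begin{lem}\label{point}
Let $C$ be a smooth projective curve over $K=\CC(B)$ with a $K$-point, and let $f:C\to X_K$ be a morphism.

(1) One can attach tails to $f$ to obtain a smooth $K$-point $c_0$ of the space of stable sections, which has no automorphisms and deforms to a free map.

(2) Suppose that $f(C)$ meets $X^0$ and that $e\gg0$. For every finite extension $K'/K$ and every $L\in\Pic^e(C)(K')$, one can attach lines to $c_0$ to obtain a smooth $K'$-point of $Z_e$ with Abel image $L$, at which the Abel map is smooth.
\end{lem}
\begin{proof}
Over $\overline K$, part (1) is the usual construction with many very free tails in general directions (\cite{GHS}). Further such tails do not affect the conclusion. Since $K$ is infinite, the pairs (point of $C$, tail at that point) for which the tail is defined over the residue field of the point are Zariski dense. We use such pairs, together with all their conjugates.

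For (2), take a general reduced divisor $D$ over $K'$ whose class is $L$ minus the Abel image of $c_0$. By \cite{GHS}, at each closed point of $D$ we can attach a free line defined over its residue field. The result is still a smooth point, and it lies in $Z_e$ by Theorem \ref{abel}(2). Moving the points of $D$ shows that the Abel map is smooth there once $\deg D>2g-2$.
\end{proof}

\begin{prop}\label{ruled}
The group $A_2(X)$ is generated by classes $f_*[S]$, where $S\to B$ is a smooth projective surface with general fiber $\PP^1$, and $f:S\to X$ restricts on the general fiber to a member of $\G_e$ without automorphisms, with $e\gg0$.
\end{prop}
\begin{proof}
\textbf{Step 1: $A_2(X)=P$.}
By the moving lemma, it suffices to consider $f:S\to X$ with $S$ smooth and $f(S)$ meeting $X^0$. Blow up the base points of a Lefschetz pencil to obtain $S\to\PP^1$. Its generic fiber $C$ has a point over $K=\CC(t)$.

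We apply Lemma \ref{point} to $f$ and to the constant map $x$, with the same $e$. The component $Z_e$ is defined over $K$, because it has a smooth $K$-point. Its Abel fibers are irreducible and rationally connected over a dense open subset of $\Pic^e(C)$. The degrees of the closed points of this subset have greatest common divisor $1$, since $\Pic^e(C)$ is smooth and has a $K$-point. So let $L$ be one of these points, with residue field $K'$. It suffices to show that $[K':K]f_*[S]\in P$.

Lemma \ref{point} gives two $K'$-points of the smooth, automorphism-free part $Y$ of the fiber over $L$. The Weil restriction of $Y$ to $K$ is geometrically rationally connected. It carries a family of cycles on $C\times X$, namely the sums of the conjugate stable sections. Let $\mathcal Y\to\PP^1$ be a smooth projective model over which this family extends.

The two points give two sections of $\mathcal Y$. Modulo ruled surfaces, they sweep out $[K':K]f_*[S]$ and $0$. By Lemma \ref{vertical}, it remains to show that a curve in a fiber $\mathcal Y_t$ sweeps out an element of $P$.

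The cycle at a geometric point of $\mathcal Y_t$ is a sum of stable maps of genus $g$ to $S_t\times X$. Each has degree one over the nodal curve $S_t$, which also has genus $g$. So every component is either a rational curve or a graph over a component of $S_t$. Components of both kinds sweep out surfaces birational to products.

\

\textbf{Step 2: products.}
Consider a rational map $C\times B\dashrightarrow X$ as a map $f:C_K\to X_K$, with $K=\CC(B)$. By Lemma \ref{point}(1), after adding tails it gives a curve in a resolution of a component of the space of stable sections of $C$. The moving lemma on this resolution reduces us to the case where $f(C_K)$ meets $X^0$. The added tails sweep out products which already have this property.

Apply Lemma \ref{point}(2) with $L$ a general \emph{constant} point of $\Pic^e(C)$. After adding surfaces ruled by free lines, we obtain a curve in a resolution of a single fiber of $Z_e\to\Pic^e(C)$. By Theorem \ref{one}(1), this curve is algebraically equivalent to a combination of rational curves. These sweep out ruled surfaces, so we may assume that $C=\PP^1$.

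The first reduction now leaves only surfaces ruled by free curves. Let $f$ be the generic ruling of such a surface. Attach to it tails in $\G_k$, with $k\gg0$, at a closed point chosen as in Lemma \ref{point}(1). By $(*)$, both the tails and the resulting comb are smooth points of main components. Their difference sweeps out our surface, and one more application of the moving lemma finishes the proof.
\end{proof}

\section{Families of spheres}

Let $\Hol_e$ be the space of maps $(\PP^1,\infty)\to(X,x)$ which belong to $\N_e$, and let $\Rat_e\subset\Hol_e$ consist of the maps to $\ell$.

\begin{prop}\label{oka}
Let $T$ be a compact oriented manifold of dimension at most $3$, possibly with boundary. Let $s:T\times\PP^1\to X$ be a $C^\infty$ family of maps of degree $e\gg0$, such that $t\mapsto s_t(\infty)$ factors through $\ell$.

(1) Suppose that $s_t(\infty)=x$ for all $t$, and that $s_t\in\Hol_e$ for $t\in\partial T$. Then a stabilization of $s|_{\partial T}$ extends to a continuous family $F:T\to\N_{e+N}$. Moreover, the cycle in $X$ formed by the difference of $F$ and $s$ is homologous to one swept out by a class in $H_{\dim T}(\G_k)$, for some $k$.

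(2) Suppose that $\partial T=\emptyset$. Then there is a continuous family $F:T\to\G_{e+N,2}$ whose marked points lie on a very free component and map to $s_t(0)$ and $s_t(\infty)$.
\end{prop}

\begin{proof}
Put $\Sigma=\{\infty\}$ in case (1), and $\Sigma=\{0,\infty\}$ in case (2). We may assume that $s$ is constant in the normal direction on a collar $T_0$ of $\partial T$.

\

\textbf{Step 1: spheres with a given jet.}
For a suitable $k$, every point of $X$ lies on a very free main curve of degree $k/2$. Take its double cover ramified at that point. Evaluation of $1$-jets is a submersion at this cover. By rescaling the source, we obtain near every point of $T_X$ a holomorphic family $G(w;m,b)$ of members of $\G_k$ with
$$G(w;m,b)=m+bw+O(w^2)$$
in local coordinates.

The map $\G_{k,1}\to X$ is a surjective submersion. Its fibers are connected over a dense Zariski open set $X_k\ni x$. We may assume that $s_t^{-1}(X_k)$ is dense for every $t$. This is clear on the collar. Elsewhere, perturb $s$ generically, keeping its values on $\Sigma$. That two given points of $\PP^1$ both map outside $X_k$ is a condition of real codimension $4$. So it never happens for two points of a fixed countable dense set.

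Take a fixed chain of $k$ free lines starting with $\ell$, and move a marked point along $\ell$. Since $\G_{k,1}\to X$ is a submersion, this extends to a continuous choice of a tail $\gamma(t,y)$ at every point $y$ near $s_t(\infty)$.

Any tail at $s_t(z)$ can be deformed to $\gamma(t,s_t(\infty))$, while its point of attachment follows the image under $s_t$ of a path from $z$ to $\infty$. To see this, use a chain of local sections of $\G_{k,1}\to X$, and pass from one to the next inside a fiber over $X_k$. We call such a deformation a \emph{route}. A route extends continuously to all sufficiently small uniform perturbations of the map, the path and the initial tail.

\

\textbf{Step 2: the equation.}
Let $V=s^*T_X$. Choose a smooth family of $\bar\partial$-operators $D_t$ on $V_t$, equal to the natural ones over $T_0$, such that $H^1(V_t(-\Sigma))=0$. A generic family will do, because for $e\gg0$ the excluded splitting types have complex codimension at least $2$. On sections vanishing on $\Sigma$, the operator $D_t$ then has a right inverse $Q_t:L^4\to W^{1,4}\subset C^0$, continuous in $t$.

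Choose a smooth map $\Phi$ from a neighborhood of the zero section of $V$ to $X$. We require that it equal $s$ on the zero section, and be holomorphic on each fiber with derivative the identity. For instance, invert the orthogonal projections to the tangent spaces in a projective embedding.

Let $q$ be the fiber coordinate in a local $D_t$-holomorphic frame. For a small section $v$ of $V_t$, the map $\Phi(z,v(z))$ is holomorphic exactly when
\begin{equation}\label{eq}
D_tv+A(z,v)=0,\qquad A=(\partial_q\Phi)^{-1}\partial_{\bar z}\Phi\,d\bar z .
\end{equation}
The term $A$ is holomorphic in $q$. Over $T_0$ it is $O(|q|^2)$.

\

\textbf{Step 3: modifying one disc.}
On a small disc $|\xi|\le r$ in $\PP^1$, and in a chart of $X$, write
$$\Phi=m(q)+a(q)\xi+b(q)\bar\xi+O(r^2).$$
Put
$$H_\lambda(\xi,q)=G\bigl(\lambda r^2/\xi;\ m(q)+a(q)\xi,\ b(q)\bigr).$$
Suppose $r\le\rho$. On the annulus of width $r\sqrt\rho$ along the boundary, $H_1-\Phi=O(r\sqrt\rho)$. Replace $\Phi$ by $H_1$ on the inner disc, and interpolate on the annulus by a cutoff function. On the annulus, $A$ and $\partial_qA$ remain bounded independently of $r$ and $\rho$. On the inner disc we set $A=0$, which is correct since $H_1$ is holomorphic. We call this disc \emph{active}.

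We can deactivate it continuously, in four stages.

(i) Widen the annulus to $r/2\le|\xi|\le r$.

(ii) Decrease $\lambda$ from $1$ to $0$. At $\lambda=0$, the sphere $G(\,\cdot\,;m,b)$ splits off as a tail at the center.

(iii) Interpolate linearly back to $\Phi$, keeping the tail.

(iv) Move the tail along a route until it equals $\gamma$ at a point near $\infty$. We then call it \emph{parked}.

During (i)--(iii), the difference to be interpolated is at most a constant times the width of the region of interpolation. So the same bounds on $A$ and $\partial_qA$ hold.

\

\textbf{Step 4: modifying most of the sphere.}
By compactness, there is a finite open cover $T_0,\dots,T_h$ of $T$ with the following properties. Only $T_0$ meets $\partial T$. For each $i\ge1$, finitely many choices of frames, charts, families $G$ and routes serve all sufficiently small discs, uniformly over $T_i$.

Choose disjoint closed discs $E_1,\dots,E_J$ of radius at most $\rho$, which avoid $\Sigma$ and cover all but area $\rho$. Take a partition of unity $(w_i)$ subordinate to the cover. Divide $[0,J+1]$ into consecutive intervals $I_i(t)$ of length $(J+1)w_i(t)$, and put
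$$\theta_{ij}(t)=\min\{1,\ \mathrm{dist}(j,\mathbb R\setminus I_i(t))\}.$$

For each $i\geq1$ and each $j$ we use one sphere, whose state is governed by $\theta_{ij}$. When $\theta_{ij}=1$, it makes $E_j$ active, using the choices made for $T_i$. It goes through (i)--(iv) as $\theta_{ij}$ decreases, and it is parked when $\theta_{ij}=0$. For given $t$ and $j$, at most one $\theta_{ij}$ is non-zero, so these instructions do not conflict.

We choose each path in (iv) to avoid $\Sigma$ and the other discs, and to end at its own parking point. We also put the paths in general position. Then at most two tails collide at any point, and such a collision is continuous in the space of stable maps.

For each $t$, all but $O(h)$ discs are either active, or have $\theta_{0j}=1$, in which case $t\in T_0$. So outside a set of area $O(\sqrt\rho)$, the new term $A$ is zero or $O(|q|^2)$. On the ball $\|v\|_\infty\le\epsilon$, the map $v\mapsto-Q_tA(\cdot,v)$ therefore has norm $O(\epsilon^2+\rho^{1/8})$ and Lipschitz constant $O(\epsilon+\rho^{1/8})$. Choose $\epsilon$ small, and then $\rho$. The fixed point $v_t$ solves \eqref{eq}, is continuous in $t$, and vanishes for $t\in\partial T$.

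Let $F_t$ be the resulting holomorphic map together with its tails. Outside the modified discs it is close to $s_t$, so the routes apply to it. At the end of stage (ii), $v_t$ is holomorphic on the inner disc. There the map is a holomorphic function of $(\xi,w)$ on the curve $\xi w=\lambda r^2$. Hence $F$ is a continuous family of stable maps.

The linearization of \eqref{eq} at $v_t$ is still surjective on sections vanishing on $\Sigma$. It defines a holomorphic bundle, which $\partial_q\Phi$ maps generically isomorphically to $F_t^*T_X$. So $H^1(\PP^1,F_t^*T_X(-\Sigma))=0$. By $(*)$, we can make all the $F_t$ main by adding more parked tails. This proves (2).

In case (1), the curves over $\partial T$ are the $s_t$ with all tails parked. On an additional collar, move the parking points into a contracted component at $\infty$, and deform the resulting fixed tail into $\R_N$. This gives the required extension.

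Finally, shrink $v_t$ to $0$ and undo the modifications, without moving the spheres along their routes. This is a homotopy, relative to $\partial T$, from $F$ to the sum of $s$ and finitely many families $T\to\G_k$ which are constant on $\partial T$. The last assertion of (1) follows.
\end{proof}

Let $\Omega^2_eX$ be the space of based continuous maps $S^2\to X$ of class $e[\ell]$.

\begin{cor}\label{top}
The pair $(X,\ell)$ is $3$-connected, and $\pi_3(X)$ is finite. The Hurewicz map and the sweeping map are isomorphisms
$$\pi_2(\Omega^2_eX,\Omega^2_e\ell)\simeq H_2(\Omega^2_eX,\Omega^2_e\ell)\simeq H_4(X).$$
\end{cor}
\begin{proof}
The variety $X$ is simply connected. By Theorem \ref{one}(1) and smoothing of combs, free rational curves generate $H_2(X)$. So $H_2(X)=\ZZ[\ell]$ by $(*)$.

The Hurewicz map $\pi_3(X)\to H_3(X)$ is onto, so every class in $H_3(X)$ is swept out by a loop in $\Omega^2_eX$. By Proposition \ref{oka}(1), it is then swept out by loops in the stacks $\G_e$. These stacks have simply connected smooth projective models, by Lemma \ref{rc}. Hence $H_3(X)=0$, and $(X,\ell)$ is $3$-connected.

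In particular, $\pi_3(X)$ is generated by the Hopf map of $\ell$. This element has finite order because $c_1(\OO_X(1))^2\neq0$ in rational cohomology.

Finally, the pair of loop spaces is $1$-connected, so the first map in the statement is onto. The composite is the Hurewicz isomorphism $\pi_4(X,\ell)\simeq H_4(X,\ell)=H_4(X)$.
\end{proof}

\begin{cor}\label{connect}
Let $B$ be a closed oriented real surface and $u:B\to X$ a smooth map. For some $k\gg0$, there is a continuous family $B\to\G_{k,2}$ whose marked points map to $u(b)$ and $x$. The first marked point lies on a very free component.
\end{cor}
\begin{proof}
The map $u$ is homotopic to a map $u':B\to S^2\to\ell$. Let $e$ be a large multiple of $|\pi_3(X)|$. Then the Whitehead product of $e[\ell]$ with any element of $\pi_2(X)$ vanishes. So there is a family $s:B\times\PP^1\to X$ of degree $e$ with $s_b(0)=u(b)$ and $s_b(\infty)=u'(b)$. Apply Proposition \ref{oka}(2). Then attach $\ell$ at $u'(b)$, and mark the point $x\in\ell$.
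\end{proof}

\section{Second Griffiths group}

The surfaces of Proposition \ref{ruled} may have non-reduced or obstructed fibers. We first remove these fibers, at the cost of passing to continuous families.

\begin{prop}\label{onto}
Every element of $A_2(X)$ equals $\Psi(z)$ for some $e$ and some $z\in H_2(\N_e)$.
\end{prop}
\begin{proof}
By stabilization, the elements of this form are a subgroup $A'\subset A_2(X)$.

\

\textbf{Step 1: $\Psi(H_2(\G_e))\subset A'$.}
Represent a class by a family over a closed surface $B$, transverse to the boundary. Since $S^2$ is simply connected, the family has a smooth section avoiding the nodes. Let $u:B\to X$ be the resulting map. Along this section, attach the curves of Corollary \ref{connect}. Both these curves and the glued curves have a marked point over $x$. Additivity of $\Psi$ on $Y_1$ gives the claim.

\

\textbf{Step 2: adding tails.}
Let $\pi:S\to B$ and $f:S\to X$ be as in Proposition \ref{ruled}, and let $L$ be ample on $S$. Choose a smooth, sufficiently ample curve $\Gamma\subset S$, of degree $m$ over $B$, such that
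\begin{equation}\label{van}
R^1\pi_*f^*T_X(\Gamma)=R^1\pi_*\bigl(f^*T_X(\Gamma)\otimes L^{-1}\bigr)=0 .
\end{equation}
Call $b\in B$ \emph{special} if $S_b$ is singular, or $f|_{S_b}$ is not free, or $\Gamma$ is ramified over $b$.

Corollary \ref{connect} gives a continuous family of tails along $f|_\Gamma$. Double each tail, by joining two copies at the point of attachment. In its fiber over $X$, a doubled tail deforms to a double cover of a very free curve, ramified at that point. By a dimension count, it deforms further to a birational very free map whose derivative at that point is still zero.

So, after a homotopy, we have a family of tails $\tau:\Gamma\to\G_{k,1}$ along $f|_\Gamma$ with the following property. Near the special fibers, $\tau$ is holomorphic, and it consists of birational very free maps with zero derivative at the point of attachment.

Attach these tails to the fibers of $S$. Away from the special points, this gives a family of combs in $Y_m/\mathfrak S_m$. It is meromorphic near the special points, so it defines a class in $H_2$ of a smooth projective model. This model is rationally connected. By additivity, $\Psi$ takes on this class the value
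\begin{equation}\label{sum}
f_*[S]+\Psi(\tau_*[\Gamma]).
\end{equation}
The second term lies in $A'$ by Step 1. It remains to show that the sum \eqref{sum} lies in $\Psi(H_2(\G_{e+mk}))$.

\

\textbf{Step 3: the special fibers.}
Restrict to a small disc $\Delta$ about a special point. Let $\mathcal S$ be the blow-up of $S\times\Delta'$ along $\Gamma\times0$, where $\Delta'$ is a disc with coordinate $\lambda$. It is a flat family of curves over $\Delta\times\Delta'$. Its restriction to $\lambda=0$ is $S\cup E$, with $E=\Gamma\times\PP^1$.

Map $E$ to $X$ by $\tau$. Map the double divisor $2S$ to $X$ by the projection to $S$ followed by $f$. These maps agree on $2S\cap E$, because the tails have zero derivative. So they define a map $F$ on $2S+E$.

The obstructions to extending $F$ successively to the divisors $S+j(S+E)$ lie in
$$H^1\bigl(S\cup E,\ F^*T_X\otimes\OO(-S)\bigr).$$
The bundle $\OO(-S)$ restricts to $\OO(\Gamma)$ on $S$, and has degree $-1$ on the tails. So this group vanishes, by \eqref{van} and because the tails are very free. The same holds after twisting by $L^{-1}$. By Artin approximation, and after shrinking the discs, $F|_{S\cup E}$ extends to a holomorphic map $\mathcal S\to X$.

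Fix a small $\lambda\ne0$. By semicontinuity, the resulting map $f_\lambda:S\to X$ satisfies $H^1(S_b,f_\lambda^*T_X\otimes L^{-1})=0$ for all $b\in\Delta$. In particular, its smooth fibers are free.

The surface $S$ is an iterated blow-up of $\Delta\times\PP^1$. Deform it so that the centers lie in distinct fibers. The bundle $L$ deforms with it, and so does $f_\lambda$, which is unobstructed. After this second deformation all the fibers are nodal, and all their components are free. They therefore define points of $\G_{e+mk}$.

Insert these deformations into the family over $B$, interpolating on annuli. We obtain a continuous map $B\to\G_{e+mk}$.

We check that the value of $\Psi$ has not changed. Each deformation is a holomorphic family of cycles over a bidisc. It gives a meromorphic map from the bidisc to a smooth projective model of $\G_{e+mk}$. The homology class in this model changes only by curves lying over the points of indeterminacy. On such curves the cycle is constant, so $\Psi$ vanishes on them. Hence \eqref{sum} lies in $A'$, and Proposition \ref{ruled} concludes the proof.
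\end{proof}

Call a boundary divisor of $\N_e$ \emph{standard} if both components of its general member are main. There is one standard divisor for each pair of degrees, because the fibers of $\G_{k,1}$ near $x$ are irreducible. Hence every standard divisor meets $\R_e$ transversally, at a curve with one node and no automorphisms.

\begin{lem}\label{std}
Let $z\in H_2(\N_e)$. After stabilizing $z$ and adding a class on which $\Psi$ vanishes, we may assume that $z$ has degree $0$ on every non-standard boundary divisor.
\end{lem}
\begin{proof}
Let $D$ be a boundary divisor with general member $C_0\cup C_1$, where $C_0$ carries the marked point. After stabilizing by $N$, the same node defines a divisor $D_N\subset\N_{e+N}$. The two new nodes define standard divisors. So it suffices to find, for each non-standard $D_N$, a curve with constant cycle which has degree $-1$ on $D_N$ and degree $0$ on the other non-standard divisors.

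Take $N\gg k\gg0$. Staying in $D_N$, degenerate the added tail to lines. Slide $2k$ of them along $C_0$ to the node, and smooth them to two main curves $\gamma_1,\gamma_2$ of degree $k$. We reach a curve with a contracted component whose four nodes lead to $C_0$, $C_1$, $\gamma_1$ and $\gamma_2$.

Varying the cross-ratio gives a curve $\overline M_{0,4}\to\N_{e+N}$ with constant cycle. Each of the four nodes contributes $-1$ to the degree on its divisor. Each of the three degenerations contributes $+1$. By $(*)$, all these divisors are standard, except the one cutting off $C_1$, which is $D_N$.
\end{proof}

We are ready to prove Theorem \ref{main}. We use Segal's theorem (\cite{Se}) that $\Rat_e\to\Omega^2_e\ell$ is a homotopy equivalence up to dimension $e$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Surjectivity.}
Let $\alpha\in H_4(X)$. By Corollary \ref{top} and Segal's theorem, $\alpha$ is swept out by a disc in $\Omega^2_eX$ with boundary in $\Rat_e$. Proposition \ref{oka}(1) replaces it by a disc in $\N_{e+N}$.

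The space $\Rat_e$ is the complement of the resultant hypersurface in an affine space. So $H_1(\Rat_e)$ is generated by a meridian, which bounds in $\R_e$. We can therefore close the disc up inside $\R_{e+N}$, obtaining $z\in H_2(\N_{e+N})$. The class of $\Psi(z)$ differs from $\alpha$ by the class of an element of $\Psi(H_2(\G_k))$. Thus $\alpha$ is algebraic.

\

\textbf{Injectivity.}
By Proposition \ref{onto}, a homologically trivial element of $A_2(X)$ equals $\Psi(z)$, with $z\in H_2(\N_e)$ and $e\gg0$. By Lemma \ref{std}, we may represent $z$ by a connected surface which meets the boundary transversally and only in standard divisors.

Move the points of intersection along these divisors, until small discs around them lie in $\R_e$. Move one further disc into the interior of $\R_e$. Now remove all these discs. What remains has the homotopy type of a graph, so we can parametrize its curves continuously. This gives
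$$y\in H_2(\Hol_e,\Rat_e),$$
which sweeps out zero in $H_4(X)$.

By Corollary \ref{top}, $y$ vanishes in $H_2(\Omega^2_eX,\Omega^2_e\ell)$. By Segal's theorem and the exact sequences of the two pairs, $y$ lifts to a class $z'\in H_2(\Hol_e)$ which vanishes in $H_2(\Omega^2_eX)$. In $\N_e$, the classes $z$ and $z'$ differ by an element of $H_2(\R_e)$. Hence $\Psi(z)=\Psi(z')$.

Oriented bordism and homology agree in degree $2$. So a surface representing $z'$ bounds a $3$-manifold in $\Omega^2_eX$. By Proposition \ref{oka}(1), a stabilization of $z'$ vanishes in $H_2(\N_{e+N})$. Therefore $\Psi(z')=0$.

The assertion about ruled surfaces is Proposition \ref{ruled}.
\end{proof}

\section{2-Fano varieties}

To apply Theorem \ref{main} to $2$-Fano varieties, we need very twisting scrolls. For smooth complete intersections they were constructed in \cite{DL}. The slope estimate below adapts the proof of stability of tangent bundles in \cite[\S2]{Hw}.

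\begin{prop}\label{twist}
Let $X$ be a smooth $2$-Fano variety whose lines through a general point form a connected variety $H$ of dimension $d\ge1$. Then conditions (1) and (3) of Hypothesis \ref{hyp} hold.
\end{prop}
\begin{proof}
Put $L=\psi|_H$. The tangent map of $H$ is finite and birational onto its image, and it pulls $\OO(1)$ back to $L$ (\cite{Ke}, \cite{HM}). By \cite[Theorem 1.4]{AC}, $-2K_H-dL$ is ample. So $H$ is Fano, which gives (1).

For (3), it suffices to find $g:\PP^1\to H$ such that every summand of $g^*T_H$ has degree at least $s$, with $2s>\deg g^*L$. Indeed, after passing to a cover we have $2(s-1)>\deg g^*L$. Attaching $s-1$ tautological curves and smoothing then gives the required $\zeta$.

By the same theorem of \cite{AC}, either $\Pic(H)=\ZZ L$, or we are in one of the following cases.

(a) $H=\PP^d$ and $L=\OO(j)$, with $jd<2(d+1)$. Take a rational normal curve, with $s=d+1$.

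(b) $H$ is the blow-up of $\PP^d$ along a linear space, and $L=\OO(2)(-E)$. Take a general rational normal curve again.

(c) $H=\PP^m\times Y$ and $L=\OO(1,1)$, where $Y$ is $\PP^m$, $\PP^{m+1}$ or a quadric $Q^{m+1}$. Covers of rational normal curves and of conics give $s=2m+2$, with degree at most $4m+2$.

(d) $H=\PP(T_{\PP^{m+1}})$ and $L=\OO(1,1)$. Over a cover of degree $m+1$ of a rational normal curve in $\PP^{m+1}$, this $\PP^m$-bundle is trivial. Take the section given by a cover of degree $m+2$ of a rational normal curve in $\PP^m$. Then $s=(m+1)(m+2)$, and the degree is $s+m(m+2)$.

\

We may now assume that $\Pic(H)=\ZZ L$ and $-K_H=\iota L$, with $2\iota\ge d+1$. Then $H$ is covered by curves of $L$-degree $1$ (\cite{CMSB}). Fix an irreducible covering family of these lines.

The tangent map sends them to lines in a projective space, and is an embedding near a general point. So a line through a general point has $T_H|_\lambda=\OO(2)\oplus\OO(1)^p\oplus\OO^{d-1-p}$, where $p=\iota-2$, and it is determined by its direction. These directions therefore form a smooth variety $\mathcal C\subset\PP^{d-1}$ of pure dimension $p$, with $2p+2\ge d-1$.

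The linear span $W$ of $\mathcal C$ has dimension at least $d-1$. If $\mathcal C$ is reducible, this holds because its components are disjoint. If $\mathcal C$ is irreducible, then by \cite[\S2]{Hw} either $\dim W=d$ or $\dim W\geq 2p+2$.

\

\textbf{Claim:} if $\mathcal Q$ is a torsion-free quotient of $T_H$ of rank $r\geq 1$, and $c_1(\mathcal Q)=tL$, then $2t>r$.

Since $H$ contains very free curves, $t\ge1$. So let $r\geq2$. Let $V$ be the kernel of $T_H\to\mathcal Q$ at a general point. Then $V\not\supset W$, and by monodromy no component of $\mathcal C$ lies in $\PP V$.

Let $\lambda$ be a general line. The affine tangent space to $\mathcal C$ at $\lambda$ is the fiber $T^+$ of $\OO(2)\oplus\OO(1)^p$. Let $a$ be the dimension of its image in $\mathcal Q$. The summand $\OO(2)$ maps non-trivially to the nef bundle $\mathcal Q|_\lambda$, so $t\ge a+1$. It is thus enough to show that $2a\ge r-1$.

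The linear space $\Lambda=\PP(V+T^+)$ has dimension $d-r+a-1$. It is tangent to $\mathcal C$ along a fiber of the projection from $\PP V$, and this fiber has dimension $p+1-a$. There are three cases.
\begin{itemize}
\item $\Lambda$ does not contain the component of $\mathcal C$ through $\lambda$. Zak's theorem on tangencies (\cite{Za}) gives $p+1-a\le d-r+a-1-p$. Hence $2a\geq 2p+2-d+r\ge r-1$.
\item $\Lambda$ contains this component, and $\mathcal C$ is irreducible. Then $d-r+a\ge d-1$, so $a\ge r-1$.
\item $\Lambda$ contains this component, and $\mathcal C$ is reducible. If $a\le p$, two disjoint components each meet $\PP V$ in dimension at least $p-a$. So $2(p-a)\le d-r-2$, an inequality which also holds if $a>p$. Again $2a\geq r-1$.
\end{itemize}
This proves the claim.

\

We conclude by the Grauert--M\"ulich argument. Choose a component of free rational curves on $H$, of degree $c\gg0$, whose evaluation map has irreducible general fiber. To obtain one, start with any component. At a general point, glue together the same number of curves from each component of its fiber, and smooth.

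Let $a_1\ge\dots\ge a_d$ be the generic splitting type of $T_H$. The relative tangent bundle of the evaluation map has summands of degree at least $-1$ on these curves. So whenever $a_i-a_{i+1}\ge2$, the sum of the first $i$ summands descends to a subsheaf of $T_H$.

Let $\mathcal Q$ be the quotient at the last such gap, or $T_H$ if there is none. On a general curve, the degrees of its summands differ by less than $d$. By the claim,
$$a_d\ \ge\ c\Bigl(\frac12+\frac1{2d}\Bigr)-d\ >\ \frac c2 ,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
We may assume that $n\ge3$ and that $X$ is not a projective space. Since broken conics join two general points, the lines through a general point form a variety of positive dimension. So Proposition \ref{twist} gives conditions (1) and (3) of Hypothesis \ref{hyp}. By \cite[Lemma 4.2]{MP}, the space of broken conics through two general points is a smooth Fano variety. This gives condition (2), with $r=2$. Now apply Theorem \ref{main}.
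\end{proof}

Both connectedness assumptions are verified in \cite[Corollaries 4.5, 4.7 and 4.8]{MP} and their proofs, for the following varieties.

\begin{cor}
Let $X$ be a smooth $2$-Fano variety of dimension $n\ge3$, of one of these types:

(1) a weighted complete intersection $X_{d_1,\dots,d_c}\subset\PP(1,1,1,a_3,\dots,a_N)$ with $\sum d_j\le a_3+\dots+a_N$;

(2) a conic-connected subvariety of $\PP^N$ of index at least $\frac{N+4}{2}$;

(3) a subvariety of $\PP^N$ with Picard group $\ZZ\,\OO_X(1)$ and index at least $\frac{3n+5}{4}$.

Then $\Griff_2(X)=0$, and every class in $H_4(X,\ZZ)$ is algebraic.
\end{cor}

For instance, case (1) includes every smooth cyclic cover of $\PP^{N-1}$ of degree $r\ge2$, branched along a hypersurface of degree $ar$ with $a\ge2$, as soon as $N>a^2(r^2-1)$.

\end{document}
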